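\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Claim}{Claim}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand\lcm{\operatorname{lcm}}
\newcommand\cP{\mathcal P}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cV{\mathcal V}
\newcommand\br{\mathbf r}

\begin{document}
\title[Correlations of divisor functions]{Correlations of divisor functions:
parallel forms and power savings}
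\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi_1,\dots,\psi_t$ be affine-linear forms on $\Z^d$, no two of them
proportional, and let $K\subseteq[-N,N]^d$ be a convex body. We evaluate
$$\sum_{n\in K\cap\Z^d}\prod_{i=1}^t\tau(\psi_i(n)),$$
with all lower order logarithmic terms, whenever no \emph{three} of the forms
have proportional linear parts. This includes systems of infinite complexity.
The error term is always $O(N^d\exp(-(\log N)^\eta))$, and it is $O(N^{d-\eta})$
if there are at most three pairs of forms with proportional linear parts.
For systems of finite complexity we obtain an explicit power saving, for
divisor functions of all orders.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\tau_k$ be the $k$-fold divisor function and let $\tau=\tau_2$. This paper
is concerned with the linear correlations
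\begin{equation}\label{corr}
 \sum_{n\in K\cap\Z^d}\tau_{k_1}(\psi_1(n))\cdots\tau_{k_t}(\psi_t(n)),
\end{equation}
where the $\psi_i:\Z^d\to\Z$ are affine-linear forms and $K\subseteq[-N,N]^d$ is
convex. We call two forms \emph{parallel} if their linear parts $\dot\psi_i$,
$\dot\psi_j$ are linearly dependent. Earlier work falls into two classes.

In the first, no two forms are parallel, so that the system has \emph{finite
complexity} in the sense of Green and Tao \cite{GT}. For these systems
Matthiesen \cite{Mat} found the leading term of \eqref{corr} when all $k_i=2$,
with relative error $o(1)$. Her theorem has been extended to other
multiplicative functions \cite{Mat2} and to short intervals \cite{MSTT}. In
\cite{MSTT} a power is saved in the correlation of $\tau_k$, less a model, with
a fixed nilsequence, but this saving is lost in the inverse theorem for the
Gowers norms. Power savings in \eqref{corr} are known for special systems, such
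as three binary forms \cite{Bro,Blo} or forms subject to a single linear
relation \cite{Bet}.

In the second class all the forms are parallel. The sum
$\sum_n\tau(n)\tau(n+h)$ was evaluated by Ingham \cite{Ing} and, with a power
saving, by Estermann \cite{Est}, and Walsh \cite{Wal} has recently obtained the
leading term of $\sum_n\tau_k(n)\tau_l(n+h)$. As far as we know, the asymptotic
for $\sum_n\tau(n)\tau(n+1)\tau(n+2)$ is still open.

We shall treat every system that does not contain three parallel forms. A
typical new case is
\begin{equation}\label{example}
 \sum_{\substack{n,m\geq1\\ n+sm<N}}\ \prod_{j=0}^{s}\tau(n+jm)\,\tau(n+jm+1),
\end{equation}
for any fixed $s$.

\subsection*{\sc Notation and statement of the main result}

\begin{definition}[Admissible systems]
A system $\Psi=(\psi_1,\dots,\psi_t)$ of affine-linear forms on $\Z^d$ is
\emph{admissible} if no form is constant, no two are rational multiples of each
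other, and no three are parallel. It then consists of \emph{pairs} of parallel
forms and of \emph{single} forms, which are parallel to no other. A pair can be
written as $\psi=\ell\xi+\psi(0)$, $\psi'=\ell'\xi+\psi'(0)$ with a primitive
linear form $\xi$. We call $\xi$ its \emph{direction}, and the non-zero integer
$\Delta=\ell'\psi-\ell\psi'$ its \emph{discriminant}.
\end{definition}

Following \cite{GT}, a set of linear forms has \emph{complexity at most one} if,
for each member $\xi$, the others can be divided into two classes neither of
which has $\xi$ in its span. This holds for any set of at most three pairwise
independent forms.

Let $c_r$ denote the Ramanujan sum. For $\br=(r_1,\dots,r_t)$ put
$[\br]=\lcm(r_1,\dots,r_t)$, and define
\begin{align*}
 h(\br)&=\E_{n\in(\Z/[\br]\Z)^d}\prod_{i=1}^tc_{r_i}(\psi_i(n)),\\
 \Lambda_{k,r}(y)&=\frac1{\varphi(r)}\operatorname*{Res}_{s=1}\
   e^{(s-1)y}\sum_{n\geq1}\frac{\tau_k(n)c_r(n)}{n^s}.
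\end{align*}
Thus $\Lambda_{k,r}$ is a polynomial; for instance
$\Lambda_{2,r}(y)=(y+2\gamma-2\log r)/r$. The main term is given by the
polynomial
$$P_\Psi(y_1,\dots,y_t)=\sum_{\br}h(\br)\prod_{i=1}^t\Lambda_{k_i,r_i}(y_i).$$
The series converges absolutely, as we check in Section \ref{local}.

\begin{mainthm}
Let $d,t,L\geq1$ and $k_1,\dots,k_t\geq2$ be integers and put
$\kappa=\sum_i(k_i-1)$. There is $\eta>0$ with the following property. Let
$\Psi:\Z^d\to\Z^t$ be an admissible system whose linear coefficients are bounded
by $L$, and suppose that $k_i=2$ whenever $\psi_i$ belongs to a pair. Let
$N\geq3$, and let $K\subseteq[-N,N]^d$ be a convex body with
$\Psi(K)\subseteq[1,N]^t$. Then
$$\sum_{n\in K\cap\Z^d}\prod_{i=1}^t\tau_{k_i}(\psi_i(n))
 =\int_KP_\Psi(\log\psi_1(x),\dots,\log\psi_t(x))\,dx+O(N^d\mathcal E),$$
where one may take
\begin{enumerate}
\item[(i)] $\mathcal E=\exp(-(\log N)^\eta)$ in all cases;
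\item[(ii)] $\mathcal E=N^{-\eta}$ if the directions of the pairs have
complexity at most one, and so whenever there are at most three pairs;
\item[(iii)] $\mathcal E=N^{-4^{-t}/(100\kappa)}$ if $\Psi$ has finite
complexity.
\end{enumerate}
The implied constant depends only on $d,t,L$ and the $k_i$.
\end{mainthm}

The estimate is uniform in the constant terms of the forms, so pairs such as
$n$, $N-n$ are allowed. To compare it with \cite{Mat}, let
$\alpha(e_1,\dots,e_t)$ be the density of the $n\in\Z^d$ with $e_i\mid\psi_i(n)$
for all $i$, and let
$$\beta_p=(1-p^{-1})^t\sum_{a_1,\dots,a_t\geq0}\alpha(p^{a_1},\dots,p^{a_t}).$$

\begin{corollary}\label{cor}
For every fixed admissible system $\Psi$, and $K$ as above,
$$\sum_{n\in K\cap\Z^d}\prod_{i=1}^t\tau(\psi_i(n))
 =\vol(K)(\log N)^t\prod_p\beta_p+O_\Psi\big(N^d(\log N)^{t-1}\big).$$
\end{corollary}

Two questions are left open. We do not treat three parallel forms, which would
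include the triple correlation mentioned above. Nor do we save a power for every
admissible system: for \eqref{example} with $s\geq3$ we only have (i).

\subsection*{\sc The method}
A factorisation $n=ab$ with $p\mid a$ corresponds to the factorisation
$n=(a/p)(pb)$. Averaging this correspondence over primes $p$ of size $J$, we
write $\tau_k$ as a short divisor sum plus terms in which a large divisor $a$
carries the weight $\E_p(p1_{p\mid a}-1)$. For a single form this weight is
removed by the Cauchy--Schwarz inequality alone. No inverse theorem and no
majorant is needed, and (iii) follows.

For a pair we show that $\tau(\psi)\tau(\psi')$, less its model, does not
correlate with nilsequences. The solutions of the underlying determinant equation
are grouped into small cells, using unipotent translations or a Farey dissection.
On a typical cell the weight behaves like a sequence of independent random
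variables, whereas a nilsequence can take only few shapes. A union bound then
suffices. We use neither Kloosterman sums nor equidistribution on nilmanifolds.

The extraction of a small prime factor is familiar from the work of Daboussi and
K\'atai \cite{Kat}. Playing large deviations of $p1_{p\mid n}-1$ against an
entropy bound is an idea of Tao \cite{Tao}, used here in a different setting.
The one deep input is the inverse theorem of Leng, Sah and Sawhney \cite{LSS},
and it is needed only for (i).

Throughout, $N$ is large, and constants may depend on $d,t,L$, the $k_i$ and,
where it appears, an arbitrary $\eps>0$. Since $K$ may be assumed non-empty,
all discriminants are $O(N)$.

\section{Local densities}\label{local}

We use two standard facts about a convex set $K\subseteq[-N,N]^d$; see
\cite[Appendix A]{GT}. For $1\leq H\leq N$, there are $O(HN^{d-1})$ lattice
points within distance $H$ of its boundary. Consequently, if $|w|\leq1$ and $w$
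is periodic modulo $q$, then
\begin{equation}\label{packing}
 \sum_{n\in K\cap\Z^d}w(n)=\vol(K)\,\E_{n\in(\Z/q\Z)^d}w(n)+O(qN^{d-1}).
\end{equation}
Logarithmic weights will be converted into cut-offs by means of
\begin{equation}\label{log}
 \log x=\int_1^N1_{x>u}\,\frac{du}u\qquad(1\leq x\leq N).
\end{equation}

\begin{lemma}[Ramanujan coefficients of $\tau_k$]\label{piltz}
The polynomial $\Lambda_{k,r}$ has degree less than $k$ and coefficients
$O(r^{-1+\eps})$. For $y\geq1$,
$$\sum_{n\leq y}\tau_k(n)c_r(n)=\varphi(r)\int_0^y\Lambda_{k,r}(\log u)\,du
 +O(r^{1+\eps}y^{1-1/k+\eps}).$$
\end{lemma}

\begin{proof}
The series $(1-X)^k\sum_{j\geq v}\tau_k(p^j)X^j$ is a polynomial whose terms have
degrees in $[v,v+k-1]$ and coefficients $O((v+1)^{k-1})$. Hence
$\tau_k(n)1_{e\mid n}=(\tau_k*g_e)(n)$, where $g_e$ is supported on multiples of
$e$ not exceeding $e^k$, and $\sum_m|g_e(m)|\ll e^\eps$. Now use
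$c_r(n)=\sum_{e\mid(r,n)}e\mu(r/e)$ and the elementary estimate
$$\sum_{n\leq x}\tau_k(n)=\int_0^x\Lambda_{k,1}(\log u)\,du+O(x^{1-1/k+\eps})$$
(see \cite[\S12.1]{Tit}), which is trivially true also for $0<x<1$.
\end{proof}

\begin{lemma}[The singular series]\label{series}
Let $\Psi$ be admissible, and let $\Delta_\Psi$ be the product of the
discriminants of its pairs. Then
$$\sum_{\br}|h(\br)|\,[\br]^{1/2}\prod_{i=1}^tr_i^{-1+1/(4t)}
 \ll|\Delta_\Psi|^\eps.$$
\end{lemma}

\begin{proof}
The summand is multiplicative. Let $r_i=p^{e_i}$ and $e=\max_ie_i\geq1$. There
are at most $(e+1)^t$ such tuples for each $e$. We have $|c_r|\leq r$ and
$$|c_{p^e}(x)|\leq p^e1_{p^e\mid x}+p^{e-1}1_{p^{e-1}\mid x}.$$
So $|h(\br)|/\prod r_i\ll p^{-e}$, the summand is $O(p^{-e/4})$, and every Euler
factor is $O(1)$.

Now let $p>2L^2$ and $p\nmid\Delta_\Psi$. If only one index has $e_i=e$, then
averaging over translations by $p^{e-1}\Z^d$ shows that $h(\br)=0$. Suppose that
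$e_i=e_j=e$ with $i\neq j$. Either $(\psi_i,\psi_j)$ is equidistributed modulo
$p^e$, or the two forms are parallel and $p$ never divides both. In both cases
$\E_n|c_{p^e}(\psi_i(n))c_{p^e}(\psi_j(n))|\ll1$, whence
$|h(\br)|/\prod r_i\ll p^{-2e}$. The Euler factor is therefore $1+O(p^{-5/4})$.
\end{proof}

Thus $P_\Psi$ is well defined, and its coefficients are $O(N^\eps)$. The identity
$e1_{e\mid x}=\sum_{r\mid e}c_r(x)$ gives
\begin{equation}\label{alpha}
 \alpha(e_1,\dots,e_t)=\frac1{e_1\cdots e_t}\sum_{r_1\mid e_1,\dots,r_t\mid e_t}h(\br).
\end{equation}
It follows that $\prod_p\beta_p=\sum_{\br}h(\br)/(r_1\cdots r_t)$. When all
$k_i=2$ this is the coefficient of the top term $y_1\cdots y_t$ of $P_\Psi$, so
Corollary \ref{cor} follows from the Main Theorem.

\section{A decomposition of the divisor functions}\label{decomposition}

Let $J$ and $R$ be parameters with
$$\exp(\sqrt{\log N})\leq J\leq R^{1/10}.$$
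Let $\cP$ be the set of primes in $(J,2J]$, write $\E_p$ for the average over
$\cP$, and put
$$u_p(a)=p1_{p\mid a}-1.$$
Since $|\cP|\gg J/\log J$, we have
\begin{equation}\label{ubound}
 \E_p|u_p(a)|\ll\log N\qquad(1\leq a\leq N^2).
\end{equation}
Let $p\in\cP$, and let $\sigma$ be a real polynomial of degree $O(1)$ with
coefficients $O((\log N)^{O(1)})$. For real $a,b>0$ put
$V(a,b)=\sigma(\log a)1_{a>R}1_{b>R}$, and define
$$B_{p,\sigma}(n)=\sum_{ab=n}\big(V(pa,b/p)-V(a,b)\big).$$

\begin{lemma}[Moving a prime]\label{moving}
We have
\begin{equation}\label{uform}
 B_{p,\sigma}(n)=\sum_{ab=n}u_p(a)\big(V(a,b)-V(pb,a/p)\big),
\end{equation}
and only terms with $a>R$ occur here. If $|w|\leq1$ and $w$ is periodic modulo
$r$, then for $0<y\leq N$
\begin{equation}\label{Bsmall}
 \sum_{n\leq y}B_{p,\sigma}(n)w(n)\ll r^2yJR^{-1}(\log N)^{O(1)}.
\end{equation}
\end{lemma}

\begin{proof}
Both sides of
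$$\sum_{ab=n}V(a,b)(1+u_p(a))=\sum_{ab=n}V(pa,b/p)(1+u_p(b))$$
equal $p\sum_{pab=n}V(pa,b)$. Rearranging, and exchanging $a$ and $b$ in one sum,
gives \eqref{uform}.

For \eqref{Bsmall}, fix the classes of $a$ and $b$ modulo $r$. Summing first over
$b$ and then over $a$, we find that the sum of $V(pa,b/p)$ over $ab\leq y$ is
$$r^{-2}\iint_{ab\leq y}V(pa,b/p)\,da\,db+O\big(yJR^{-1}(\log N)^{O(1)}\big).$$
The same holds with $1$ in place of $p$, and the two integrals are equal.
\end{proof}

We call $g$ \emph{divisor-bounded} if $g(n)\ll(\tau(n)\log N)^{O(1)}$ for
$n\leq N$. This property is preserved by Dirichlet convolution. Put
$$R_0=N^{1/(10\kappa)}.$$

\begin{proposition}[The model]\label{model}
Let $2\leq k\leq\kappa+1$, $R\leq R_0$ and $Z=2JR^2$. On $[1,N]$ we have
$\tau_k=\tau_k^\sharp+E_k+g$, where
\begin{enumerate}
\item[(a)] $\tau_k^\sharp(n)=\sum_{e\mid n}\rho_e(\log n)$, where the $\rho_e$ are
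polynomials of degree less than $k$ which vanish for $e>Z^{k-1}$ and whose
coefficients are divisor-bounded functions of $e$;
\item[(b)] $E_k$ is a sum of $O(1)$ functions $g'*\E_pB_{p,\sigma_p}$, with $g'$
divisor-bounded;
\item[(c)] $g$ is divisor-bounded and supported on
$[1,Z^{k-1}]\subseteq[1,N^{1/2}]$.
\end{enumerate}
For $k=2$ we have $E_2=\E_pB_{p,\sigma_p}$ with $\sigma_p(y)=y/\log p$.
\end{proposition}

\begin{proof}
Given $l\geq0$, let $\sigma_p$ be the polynomial of degree $l+1$ with
$\sigma_p(0)=0$ and $\sigma_p(y+\log p)-\sigma_p(y)=y^l$. Its coefficients are
$O((\log N)^l)$, and
\begin{equation}\label{telescope}
 (\log^l*1)(n)-B_{p,\sigma_p}(n)
 =\sum_{ab=n}\big((\log a)^l+V(a,b)-V(pa,b/p)\big).
\end{equation}
The summand vanishes when $a>R$ and $b>pR$. If $n>Z$, the remaining terms are of
two disjoint kinds. Either $a\leq R$, and the summand is
$(\log a)^l-\sigma_p(\log pa)1_{pa>R}$; or $b\leq pR$, and it is
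$(\log a)^l+\sigma_p(\log a)1_{b>R}$. Averaging over $p$, we obtain
$$\log^l*1=\sum_{j\leq l+1}g_j*\log^j+\E_pB_{p,\sigma_p}+g$$
on $[1,N]$, with $g_j$ and $g$ divisor-bounded and supported on $[1,Z]$.
Starting from $\tau_1=\log^0$ and using $\tau_{k+1}=\tau_k*1$, it follows by
induction that $\tau_k=\sum_{j<k}g_j*\log^j+E_k+g$, with new divisor-bounded
functions $g_j$, $g$ supported on $[1,Z^{k-1}]$. Take
$\rho_e(y)=\sum_jg_j(e)(y-\log e)^j$.
\end{proof}

In particular $\tau_k^\sharp$ is divisor-bounded. Its correlations can be
computed directly.

\begin{lemma}[Correlations of the model]\label{modelsum}
Let $\Psi$ and $K$ be as in the Main Theorem. For each $i$ let
$\tau_{k_i}^\sharp$ be formed with its own parameters $J,R$, where
$R_*\leq R\leq R_0$. Then
$$\sum_{n\in K\cap\Z^d}\prod_{i=1}^t\tau_{k_i}^\sharp(\psi_i(n))
 =\int_KP_\Psi(\log\psi_1,\dots,\log\psi_t)+O(N^{d+\eps}R_*^{-1/20}).$$
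\end{lemma}

\begin{proof}
Expand the models. The divisors that occur satisfy $e_1\cdots e_t\ll N^{0.21}$.
By \eqref{packing}, \eqref{log} and \eqref{alpha}, the sum equals
$$\int_K\sum_{\br}h(\br)\prod_{i=1}^t\Lambda^\sharp_{i,r_i}(\log\psi_i)
 +O(N^{d-1/2}),$$
where $\Lambda^\sharp_{i,r}=\sum_{e:\,r\mid e}\rho_e/e$ is formed from the $i$th
model and has coefficients $O(N^\eps/r)$. By Lemma \ref{series}, the terms with
$[\br]>R_*^{1/10}$ contribute $O(N^\eps R_*^{-1/20})$ to this series and to
$P_\Psi$. By the same lemma, it remains to show that
\begin{equation}\label{match}
 \Lambda_{k_i,r}(y)-\Lambda^\sharp_{i,r}(y)\ll r^3N^\eps R^{-9/10}
 \qquad(0\leq y\leq\log N),
\end{equation}
since the right side is at most $N^\eps R_*^{-1/2}/r$ when $r\leq R_*^{1/10}$.

Write $k=k_i$. The function $m\mapsto c_r(em)$ has period $r$ and mean
$\varphi(r)1_{r\mid e}$. So for $1\leq x\leq N$
$$\sum_{n\leq x}\tau_k^\sharp(n)c_r(n)
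 =\varphi(r)\int_0^x\Lambda^\sharp_{i,r}(\log u)\,du+O(r^2Z^{k-1}N^\eps).$$
By \eqref{Bsmall}, the corresponding sum for $E_k+g$ is
$O(r^3N^{1+\eps}R^{-9/10})$. Comparing with Lemma \ref{piltz}, we get
$$\int_0^x(\Lambda_{k,r}-\Lambda^\sharp_{i,r})(\log u)\,du
 \ll r^3N^{1+\eps}R^{-9/10}.$$
The left side is $xQ(\log x)$, where $Q$ is the polynomial with
$Q+Q'=\Lambda_{k,r}-\Lambda^\sharp_{i,r}$. As $Q$ has bounded degree, the range
$N/3\leq x\leq N$ controls its coefficients up to a power of $\log N$, and
\eqref{match} follows.
\end{proof}

\section{Single forms}\label{single}

We recall the box inequality \cite[Appendix B]{GT}. Let $[T]=\{1,\dots,T\}$ and
let $\mathcal C$ denote complex conjugation. If $|b_j|\leq1$ and $b_j(x)$ does not
depend on $x_j$, then
\begin{equation}\label{box}
 \Big|\E_{x\in[T]^s}G(x)\prod_{j=1}^sb_j(x)\Big|^{2^s}
 \leq\E_{x^0,x^1\in[T]^s}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}G(x^\omega),
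\end{equation}
where $x^\omega=(x_1^{\omega_1},\dots,x_s^{\omega_s})$.

\begin{proposition}\label{singleprop}
Let $\Psi$ and $K$ be as in the Main Theorem, and let $\psi_1$ be a single form.
Let $E_k$ be as in Proposition \ref{model}, with $J=R^{2^{-t-3}}$. If
$f_2,\dots,f_t$ are divisor-bounded, then
$$\sum_{n\in K\cap\Z^d}E_k(\psi_1(n))\prod_{j=2}^tf_j(\psi_j(n))
 \ll N^{d+\eps}J^{-2^{-t}}.$$
\end{proposition}

\begin{proof}
Extend the $f_j$ by zero outside $[1,N]$. By \eqref{uform}, for $m\leq N$ we have
$$E_k(m)=\sum_{ab=m}\E_pW_{p,b}(a)u_p(a),$$
where $W_{p,b}:\Z\to\R$ is supported on $(R,N/b]$ and has total variation
$O(N^\eps)$. In particular $b\leq N/R$.

Choose vectors $v_1,\dots,v_t\in\Z^d$ of size $O(1)$ with
$\lambda_j=\dot\psi_1(v_j)\neq0$ for all $j$, and $\dot\psi_j(v_j)=0$ for
$j\geq2$. Put $T=\lceil J^{2^{t+1}+1}\rceil$. For each $b$, the sum runs over the
$n$ with $b\mid\psi_1(n)$, and we write $a=\psi_1(n)/b$. Replace $n$ by
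$n+b\sum_jx_jv_j$, which replaces $a$ by $a+\lambda\cdot x$, and average over
$x\in[T]^t$.

We now undo this shift in the factors $1_K$ and $W_{p,b}$. The first change
affects only points $n$ within $O(TN/R)$ of the boundary of $K$, and for each of
them only $O(N^\eps)$ values of $b$. The second costs $O(JTN^{d-1+\eps})$ for each
$b$, by the bound on the variation. The total error is
$O(N^{d+\eps}JT/R)=O(N^{d+\eps}/J)$.

What remains is a sum over $O(N^{d+\eps})$ pairs $(n,b)$ of averages
$$\E_{x\in[T]^t}U(a+\lambda\cdot x)
 \prod_{j=2}^tf_j\Big(\psi_j(n)+b\sum_ix_i\dot\psi_j(v_i)\Big),$$
where $U=\E_p\alpha_pu_p$ with $\alpha_p=W_{p,b}(a)\ll N^\eps$. The $j$th factor
does not depend on $x_j$. By \eqref{box} it suffices to prove that
\begin{equation}\label{cube}
 \E_{(p_\omega)}\Big|\E_{x^0,x^1\in[T]^t}\prod_{\omega\in\{0,1\}^t}
 u_{p_\omega}(a+\lambda\cdot x^\omega)\Big|\ll J^{-1}(\log J)^{O(1)}.
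\end{equation}
The product has size and period $O(J^{2^t})$. With an error $O(1/J)$ we may thus
average over complete residue systems, and the average then factorises over the
distinct primes among the $p_\omega$. A prime that occurs once gives the factor
$0$. If $p$ occurs $m\geq2$ times, its factor is at most $4p^{m-2}$ in modulus,
because any two of the numbers $a+\lambda\cdot x^\omega$ are independent and
uniformly distributed modulo $p$. So each block of $m\geq2$ equal primes
contributes $O(|\cP|^{1-m}J^{m-2})=O(J^{-1}(\log J)^m)$ to \eqref{cube}. Summing
over the partitions of $\{0,1\}^t$ into such blocks completes the proof.
\end{proof}

\section{Reduction to a non-correlation estimate}\label{reduction}

The only property of nilsequences that we need is the following.

\begin{definition}[Entropy]
Let $\cB=\Z^5\cap[-J^3,J^3]^5$ and $H\geq1$. A $1$-bounded function $F:\R\to\C$
has \emph{entropy at most $H$} if there is a set of at most $J^H$ $1$-bounded
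functions on $\cB$ such that, for every real polynomial $\mu$ of degree at most
$3$ in five variables, one of them differs from $F\circ\mu$ by at most $1/J$ at
every point of $\cB$.
\end{definition}

For example, $F(x)=e^{2\pi i\theta x}$ has entropy $O(1)$, uniformly in $\theta$,
as one sees by rounding the coefficients of $\theta\mu$ modulo $1$. The next
proposition will be proved in Section \ref{pairs}.

\begin{proposition}[Non-correlation of shifted products]\label{noncorr}
There is a constant $C_0\geq10$ with the following property. Let
$\psi(m)=\ell m+\psi(0)$ and $\psi'(m)=\ell'm+\psi'(0)$ be integral forms with
$0<|\ell|,|\ell'|\leq L$ and $\Delta=\ell'\psi-\ell\psi'\neq0$. Let $I$ be an
interval on which both take values in $(N^{1/2},N]$. Let
$\tau^\sharp=\tau_2^\sharp$ be formed with parameters $J$ and $R=R_0$. If $F$ has
entropy at most $H$, and $J^{C_0H}\leq R_0$, then
$$\sum_{m\in I}\big(\tau(\psi(m))\tau(\psi'(m))
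 -\tau^\sharp(\psi(m))\tau^\sharp(\psi'(m))\big)F(m)\ll NJ^{-1/1000}.$$
\end{proposition}

\subsection*{\sc The inverse theorem}
For $f:\Z\to\C$ supported on $[-dLN,dLN]$, put
$$\|f\|_{U^s}^{2^s}=N^{-s-1}\sum_{y\in\Z,\,h\in\Z^s}\
 \prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(y+\omega\cdot h).$$
We use the definitions of \cite{GT2} for filtered nilmanifolds, Mal'cev bases,
metrics and polynomial sequences. We say that a nilsequence
$\chi(n)=\Phi(g(n)\Gamma)$ has \emph{size at most $D$} if $\dim G\leq D$, the
Mal'cev basis is $e^D$-rational, and $\Phi$ is $1$-bounded and $1$-Lipschitz.

\begin{theorem}[Leng--Sah--Sawhney {\cite[Theorem 1.2]{LSS}}]\label{inverse}
Let $s\geq2$ and $0<\delta<1/10$. If $|f|\leq1$ and $\|f\|_{U^s}\geq\delta$, then
there is a nilsequence $\chi$ of degree $s-1$ and size at most
$D=(\log(1/\delta))^{O_s(1)}$ with $|\sum_nf(n)\chi(n)|\geq e^{-D}N$.
\end{theorem}

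\begin{lemma}[Nilsequences have small entropy]\label{entropy}
Let $2\leq D\leq\log J$. A product of $O(1)$ nilsequences of degree $O(1)$ and
size at most $D$ extends to a function on $\R$ of entropy at most $D^{O(1)}$.
\end{lemma}

\begin{proof}
It suffices to approximate one nilsequence $\Phi(g(n)\Gamma)$ to within $J^{-2}$.
Let $X_1,X_2,\dots$ be the Mal'cev basis, and let $s_i$ be the largest $j$ with
$\exp(X_i)\in G_j$. By \cite[Lemma 6.7]{GT2}, the $i$th coordinate of $g$ is a
polynomial of degree at most $s_i$. This extends $g$ to $\R$.

Let $\mathcal G$ be the set of maps $\Z^5\to G$ whose $i$th coordinate is a
polynomial of degree at most $3s_i$ for each $i$. It contains $g\circ\mu$. By the
same lemma, $\mathcal G$ is the group of polynomial maps for the filtration
$(G_{\lceil j/3\rceil})_j$. Let $q$ be a polynomial with integer coefficients and
degree at most $3s_i$. Multiplication on the right by $\exp(qX_i)$ adds $q$ to the
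$i$th coordinate, and changes neither the earlier coordinates nor the cosets
modulo $\Gamma$. Doing this for $i=1,2,\dots$ in turn, we may replace $g\circ\mu$
by an element of $\mathcal G$ all of whose $O(D)$ coefficients lie in $[0,1)$.
Its coordinates on $\cB$ are at most $J^{O(1)}$.

By the Baker--Campbell--Hausdorff formula, the coordinates of $xy^{-1}$ are
polynomials of bounded degree in those of $x$ and $y$, with coefficients at most
$\exp(D^{O(1)})$; see \cite[Appendix B]{Leng}. They vanish when $x=y$, and the
largest of their moduli bounds the distance from $x\Gamma$ to $y\Gamma$. Hence
rounding the $O(D)$ coefficients to multiples of $J^{-D^C}$, for a large constant
$C$, changes the values on $\cB$ by at most $J^{-2}$. There are $J^{D^{O(1)}}$
possible outcomes.
\end{proof}

We call $f$ \emph{tame} if it is supported on $[-dLN,dLN]$ and
$\sum|f|^r\ll_rN(\log N)^{O_r(1)}$ for every $r\geq1$. In the next two lemmas
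$\xi_1,\dots,\xi_m$, $m\leq t$, are pairwise independent primitive linear forms
with coefficients bounded by $L$, the functions $f_1,\dots,f_m$ are tame, and
$K\subseteq[-N,N]^d$ is convex. The first lemma is a standard generalised von
Neumann inequality, with polynomial bounds.

\begin{lemma}\label{neumann}
Suppose that $\xi_2,\dots,\xi_m$ can be divided into $s$ classes, possibly empty,
none of which has $\xi_1$ in its span, where $2\leq s\leq t+1$. Let
$N^{-c}\leq\delta\leq1/\log N$, where $c>0$ is a small constant, and let
$|w|\leq1$ be periodic modulo $q\leq1/\delta$. If
$$\Big|\sum_{n\in K\cap\Z^d}w(n)\prod_{j=1}^mf_j(\xi_j(n))\Big|\geq\delta N^d,$$
then $\|f_1\|_{U^s}\geq\delta^{O(1)}$.
\end{lemma}

\begin{proof}
By H\"older's inequality, any $\theta N^d$ points contribute at most
$\theta^{1/2}N^d(\log N)^{O(1)}$ to the sum. For a large constant $C$ we may
therefore replace $f_j$ by $f_j1_{|f_j|\leq\delta^{-C}}$ for $j\geq2$, at the cost
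of halving $\delta$. Choose $v_i\in\Z^d$ of size $O(1)$, annihilated by the $i$th
class, with $\lambda_i=\xi_1(v_i)\neq0$. Shift $n$ by $q\sum_ix_iv_i$ and average
over $x\in[T]^s$, where $T=\lfloor\delta^CN\rfloor$. The shift does not affect
$w$, and by the first sentence it can be undone in $1_K$. Now \eqref{box} and
H\"older's inequality give
\begin{align*}
 \delta^{O(1)}N&\leq\sum_y\E_{x^0,x^1}\prod_\omega
   \mathcal C^{|\omega|}f_1(y+q\lambda\cdot x^\omega)\\
 &=\sum_{y,h}\prod_{i=1}^s\nu_i(h_i)\prod_\omega
   \mathcal C^{|\omega|}f_1(y+\omega\cdot h),
\end{align*}
where $\nu_i$ is the distribution of $q\lambda_i(x_i^1-x_i^0)$. The Fourier
transform of $\nu_i$ is non-negative and has integral $1/T$. Expand each $\nu_i$
and apply the Gowers--Cauchy--Schwarz inequality. Since the $U^s$ norm is
invariant under linear phases, the last sum is at most
$T^{-s}N^{s+1}\|f_1\|_{U^s}^{2^s}$.
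\end{proof}

Theorem \ref{inverse} applies only to bounded functions. We get round this by
passing to dual functions, a device used in \cite{Man} and \cite{TT}.

\begin{lemma}\label{dual}
Let $\log\log N\leq\log(1/\delta)\leq(\log N)^c$, where $c>0$ is a small constant,
and suppose that $|\sum_{n\in K\cap\Z^d}\prod_jf_j(\xi_j(n))|\geq\delta N^d$. Then
there are an interval $I$ and a product $F$ of $m-1$ nilsequences of degree $O(1)$
and size at most $D=(\log(1/\delta))^{O(1)}$ such that
$|\sum_{x\in I}f_1(x)F(x)|\geq e^{-D}N$.
\end{lemma}

\begin{proof}
If $m\geq2$, put
$$g(y)=N^{1-d}\sum_{\substack{n\in K\cap\Z^d\\ \xi_m(n)=y}}\
 \prod_{j<m}f_j(\xi_j(n)).$$
On such a fibre each $\xi_j$, $j<m$, takes each value $O(N^{d-2})$ times. So
$|g|\leq(\log N)^{O(1)}$ by H\"older's inequality. Our sum is
$N^{d-1}\sum_yf_m(y)g(y)$, whence $\sum|g|^2\geq\delta^{O(1)}N$. In other words,
the sum is still at least $\delta^{O(1)}N^d$ when $f_m$ is replaced by $\bar g$.
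Lemma \ref{neumann}, with $\xi_m$ in the role of $\xi_1$ and classes of at most
one element, gives $\|g\|_{U^s}\geq\delta^{O(1)}$ for $s=\max(2,m-1)$. By Theorem
\ref{inverse}, $g$ correlates with a nilsequence $\chi_m$. That is, we may replace
$f_m$ by $\chi_m1_{[-dLN,dLN]}$, at the cost of raising $\log(1/\delta)$ to a
bounded power. Repeat this for $f_{m-1},\dots,f_2$.

Finally choose $v\in\Z^d$ of size $O(1)$ with $\xi_1(v)=1$, and split $\Z^d$ into
lines $\{n_0+xv:x\in\Z\}$ with $\xi_1(n_0)=0$. Only $O(N^{d-1})$ of them meet $K$,
each in an interval. The line with the largest contribution gives the result.
\end{proof}

\begin{proof}[Proof of the Main Theorem from Proposition \ref{noncorr}]
We may assume that $\psi_i>N^{1/2}$ on $K$ for all $i$, since this changes both
sides by $O(N^{d-1/2+\eps})$. Then $\tau_{k_i}=\tau_{k_i}^\sharp+E_{k_i}$ at all
the arguments that occur.

For the single forms take $R=R_1$, a fixed positive power of $N$ with
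$R_1\leq R_0$, and $J=R_1^{2^{-t-3}}$. By Proposition \ref{singleprop} we may
replace their factors by models, one at a time, with an error
$O(N^{d+\eps}R_1^{-4^{-t}/8})$. If there are no pairs, take $R_1=R_0$. Then Lemma
\ref{modelsum} gives (iii).

For the pairs take $R=R_0$, with $J$ to be chosen. In view of Lemma
\ref{modelsum}, it remains to replace their factors by models, one pair at a
time. On grouping the forms by direction, each replacement produces an error
\begin{equation}\label{error}
 \sum_{n\in K\cap\Z^d}\prod_{j=1}^mf_j(\xi_j(n)),
\end{equation}
where $f_1$ is the difference in Proposition \ref{noncorr}, restricted to an
interval. All the $f_j$ can be taken tame, by the standard moment bounds for
$\tau$.

For (i), take $R_1=R_0$, and $J=\exp(\sqrt{\log N})$ for the pairs. Suppose that
\eqref{error} exceeds $N^d\exp(-(\log N)^\eta)$ in modulus. Lemmas \ref{dual} and
\ref{entropy} give $|\sum_{x\in I}f_1(x)F(x)|\geq e^{-D}N$, where $D$ and the
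entropy $H$ of $F$ are at most $(\log N)^{O(\eta)}$. If $\eta$ is small, then
$J^{C_0H}\leq R_0$ and $e^D\leq J^{1/2000}$. This contradicts Proposition
\ref{noncorr}.

For (ii), take $J$ for the pairs to be a fixed power of $N$, so small that
Proposition \ref{noncorr} applies to all linear phases. Then
$$\|f_1\|_{U^2}^4\leq N^{-3}\|\widehat{f_1}\|_\infty^2\sum|f_1|^2
 \ll J^{-1/500}(\log N)^{O(1)}.$$
Apply Lemma \ref{neumann} with $s=2$ to the directions of the pairs. We obtain a
constant $c'\in(0,1/2)$, independent of $R_1$, with the following property. If in
\eqref{error} the factors of the single forms are replaced by a $1$-bounded
function of period at most $N^{c'}$, and $K$ by any convex subset, then the sum is
$O(N^{d-c'})$. By Proposition \ref{model}(a) and \eqref{log}, the product of the
models of the single forms is a combination of such functions and cut-offs, with
periods at most $R_1^{3\kappa}$ and total mass $O(N^\eps R_1^{3\kappa})$. Taking
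$R_1=N^{c'/(6\kappa)}$ gives (ii).
\end{proof}

\section{Non-correlation of shifted products}\label{pairs}

In this section we prove Proposition \ref{noncorr}. We use repeatedly that
$\log N=J^{o(1)}$. The source of cancellation is the following lemma.

\begin{lemma}[Large deviations]\label{deviation}
Let $J^{1/200}\leq M\leq J$. Let $\cV\subseteq\Z^2$ be a set of at most $M$
pairwise non-parallel vectors with $0<v_1\leq J^{1/3}$ and $|v_2|\leq J^{1/3}$.
Let $\cF$ be a finite set of functions $\cV\times\cP\to\C$, all bounded by $O(1)$.
Call $(x,y)$ \emph{bad} if $\gcd(x,y)\leq J$ and
$$\max_{\phi\in\cF}\Big|\sum_{v\in\cV}\E_p\,\phi(v,p)u_p(v_1x+v_2y)\Big|>M^{3/4}.$$
Let $1\leq y\leq N$ and $1\leq\nu\leq\log N$ be integers. In any progression with
common difference $1$ or $y$ and at least $J^{5\nu}$ terms, the proportion of $x$
for which $(x,y)$ is bad is at most $|\cF|M^{-\nu/4}$.
\end{lemma}

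\begin{proof}
Fix $\phi$ and put $X_p(x)=\sum_v\phi(v,p)u_p(v_1x+v_2y)$. If $p\mid y$ and
$\gcd(x,y)\leq J$, then every $u_p$ here equals $-1$. Such primes therefore
contribute $O(M\log N/|\cP|)$, which is less than $\frac12M^{3/4}$.

Let $p\nmid y$. The vectors of $\cV$ are pairwise non-parallel modulo $p$, so at
most one of the numbers $v_1x+v_2y$ is divisible by $p$. Hence $X_p\ll J$. As $x$
runs modulo $p$, the mean of $X_p$ is $0$ and the mean of $|X_p|$ is $O(M)$.
Consequently $\sum_{p\nmid y}\E|X_p|^b\leq M(C_1J)^b$ for all $b\geq2$.

Expand the $2\nu$th moment of $|\cP|^{-1}\sum_{p\nmid y}X_p$ over the progression.
Each product has period at most $(2J)^{2\nu}$, coprime to the common difference,
and size at most $(C_1J)^{2\nu}$. Completing the averages therefore costs at most
$1$ in total. After completion, a product vanishes unless each of its primes
occurs at least twice, in which case there are at most $\nu$ distinct primes.
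There are at most $(2\nu)^{2\nu}$ partitions of the $2\nu$ indices, so the moment
is at most $(C_2\nu\log J)^{2\nu}M^\nu$. By Markov's inequality, the sum exceeds
$\frac12M^{3/4}$ in modulus for a proportion at most
$(2C_2\nu\log J)^{2\nu}M^{-\nu/2}\leq M^{-\nu/4}$ of the $x$. Now sum over $\phi$.
\end{proof}

\subsection*{\sc Preliminary reductions}
Keep $J$ fixed and let $\sigma_p(y)=y/\log p$. For $R\geq R_0$ put
$\theta_R=\tau-\E_pB_{p,\sigma_p}$, where $B_{p,\sigma_p}$ is formed with the
parameter $R$. On $(N^{1/2},N]$ we have $\theta_{R_0}=\tau^\sharp$, and
$\theta_R=\tau$ if $R\geq N^{1/2}$. We pass from one to the other by doubling $R$,
alternately in the two factors. The difference in Proposition \ref{noncorr}
becomes a sum of $O(\log N)$ terms
$$(\theta_{2R}-\theta_R)(\psi(m))\,\theta_{2R}(\psi'(m))
 \quad\text{and}\quad
 \theta_R(\psi(m))\,(\theta_{2R}-\theta_R)(\psi'(m)).$$
By symmetry we may suppose that the difference is evaluated at $\psi(m)$.

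By \eqref{uform}, this difference is a sum over divisors $a>R$ of $\psi(m)$,
weighted by $u_p(a)$. Write the other factor by \eqref{telescope}, with $l=0$, as
a sum over the smaller member $c$ of a factorisation of $\psi'(m)$. Only
$c\leq\min(N^{1/2},4JR)$ occur, so $c\leq4Ja$. Remove the logarithms by
\eqref{log} and split $a$ and $c$ dyadically. We obtain a combination, of total
mass $(\log N)^{O(1)}$, of sums
$$S=\sum_{a,c}\ \sum_{\substack{m:\ a\mid\psi(m)\\ c\mid\psi'(m)}}
 F(m)\,\E_p\frac{u_p(a)}{\log p}\,1_\Omega(a,c,m,p).$$
Here $\Omega$ is defined by $O(1)$ polynomial inequalities of bounded degree.
These include $m\in I$, $A<a\leq2A$ and $C<c\leq2C$, where
$$R_0\leq A\leq N,\qquad \tfrac12\leq C\leq N^{1/2},\qquad C\leq8JA.$$
It suffices to show that $S\ll NJ^{-1/900}$.

Put $T=\lfloor J^{1/100}\rfloor$. Note that $\gcd(a,c)$ divides $\Delta$, and that
$\Delta\ll N$. The number of $m\in I$ with $\gcd(\psi(m),\psi'(m))>T$ is at most
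$$N\sum_{g\mid\Delta,\ g>T}\frac1g
 \leq NT^{-1/4}\prod_{p\mid\Delta}(1-p^{-3/4})^{-1}
 \leq NT^{-1/4}\exp\big(O((\log N)^{1/4})\big).$$
By \eqref{ubound} and the Cauchy--Schwarz inequality, these $m$ contribute at most
$NT^{-1/8}J^{o(1)}$, which is acceptable. From now on we restrict $S$ to
$\gcd(a,c)\leq T$.

By a \emph{pattern} we mean a function $1_U(w,p)F(\mu(w))$ on $\cB\times\cP$,
where $\mu$ is a real polynomial of degree at most $3$, and $U$ is defined by
$O(1)$ polynomial inequalities of bounded degree in $(w,p)$ together with a
condition on $w$ modulo $\ell\ell'$. As a function of the $O(1)$ coefficients of a
polynomial, its sign at a given point is decided by a hyperplane. An arrangement
of $J^{O(1)}$ hyperplanes in bounded dimension has $J^{O(1)}$ faces, so there are
only $J^{O(1)}$ sets $U$. Hence there are $J^{O(H)}$ $1$-bounded functions such
that every pattern is within $1/J$ of one of them that is supported on the same
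set $U$. We call these the \emph{approximants}.

\subsection*{\sc The case $A\geq CT^2$}
Let $\mathcal S$ be the set of $(a,b,c,m)\in\Z^4$ with
$$\psi(m)=ab,\quad c\mid\psi'(m),\quad\gcd(a,c)\leq T,\quad
 C<c\leq2C,\quad1\leq b\leq N/A.$$
The map $(a,m)\mapsto(a+\ell c,m+bc)$ permutes $\mathcal S$. Therefore
\begin{multline}\label{unipotent}
 S=\frac1T\sum_{(a,b,c,m)\in\mathcal S}\ \sum_{j=1}^T
 \E_p\frac{u_p(a+\ell jc)}{\log p}\\
 \times1_\Omega(a+\ell jc,c,m+jbc,p)F(m+jbc),
\end{multline}
and only quadruples with $A/2\leq a\leq3A$ contribute. The second line is a
pattern in $(j,p)$. Apply Lemma \ref{deviation} with
$\cV=\{(1,\ell j):j\in[T]\}$, $M=T$ and $(x,y)=(a,c)$, taking for $\cF$ the
approximants divided by $\log p$. By \eqref{ubound}, the sum over $j$ is
$O(T\log N)$ in all cases, and it is $O(T^{3/4})$ unless $(a,c)$ is bad.

Every quadruple satisfies
\begin{equation}\label{congruence}
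 \ell'ab\equiv\Delta\pmod c,
\end{equation}
and $m$ is determined by $a$ and $b$. Given $b$ and $c$, this confines $a$ to
$O(\gcd(b,c))$ classes modulo $c$. The number of choices for $b$, $c$ and the
class is $O((N/A)\sum_{c\leq2C}\tau(c))=O(NCA^{-1}\log N)$. Each class has between
$A/C$ and $O(A/C)$ members in $[A/2,3A]$. So at most $O(N\log N)$ quadruples
contribute, and those that are not bad give $O(NT^{-1/4}\log N)$ in
\eqref{unipotent}.

To count the bad ones, choose $\nu_1\leq\nu_2$, both $O(H)$, with
$$|\cF|T^{-\nu_1/4}\leq J^{-1},\qquad|\cF|T^{-\nu_2/4}\leq J^{-5\nu_1-1}.$$
We have $A\geq R_0\geq J^{5\nu_2}$ if $C_0$ is large. If $A/C\geq J^{5\nu_1}$,
apply the lemma with $\nu_1$ to each class modulo $c$. This shows that there are
$O(NJ^{-1}\log N)$ bad quadruples. If $A/C<J^{5\nu_1}$, apply it with $\nu_2$ to
the whole interval $[A/2,3A]$. There are then $O(ACJ^{-5\nu_1-1})$ bad pairs
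$(a,c)$, and by \eqref{congruence} each admits $O(TN/(AC)+1)$ values of $b$. Since
$AC\leq J^{5\nu_1}N$, there are $O(N/J)$ bad quadruples. In both cases
$S\ll NT^{-1/4}\log N$.

\subsection*{\sc The case $A<CT^2$}
Now $AC\leq T^2N$. Put
$$Q=\lceil T^2N/(AC)\rceil\ll T^2N/(AC),\qquad Y=T^{30}.$$
For given $a$ and $c$ with $\gcd(a,c)\leq T$, at most $O(Q)$ values of $m$ occur
in $S$.

Let $j=\lfloor c/a\rfloor$, which takes $O(T^2C/A)$ values. Let $r/q<r'/q'$ be the
consecutive Farey fractions of order $Y$ with $r/q\leq c/a-j<r'/q'$. Then
$qr'-q'r=1$ and $q+q'>Y$, and
$$\binom ac=\gamma\binom xy,\qquad
 \gamma=\begin{pmatrix}q&q'\\ r+jq&r'+jq'\end{pmatrix}\in\mathrm{SL}_2(\Z),$$
with integers $x\geq1$, $y\geq0$. The vector $(q,q')$ is primitive and determines
$r$ and $r'$. The data $(j,q,q',x,y)$ correspond bijectively to the pairs $(a,c)$,
and $\gcd(x,y)=\gcd(a,c)\leq T$. In particular $y\geq1$, as otherwise $a\leq YT$.

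We discard the pairs with $q_0=\min(q,q')<Y/T^5$. For these, $c/a-j$ is within
$2/(q_0Y)$ of a fraction in $[0,1]$ with denominator $q_0$. Given $a$, $j$ and
$q_0$, this allows $O(A/Y)$ values of $c$, because $A\geq Y^2$. So $O(ACT^{-3})$
pairs are discarded, and they contribute $O(NT^{-1}\log N)$.

Let $\cV$ be the set of the remaining vectors $(q,q')$, and let $M=Y^2$. We now
have $x,y\leq X=2AT^5/Y$. Group the terms of $S$ into \emph{cells} according to
$(j,x,y)$. The number of cells is at most a constant times
\begin{equation}\label{cells}
 (T^2C/A)X^2\ll T^{12}AC/Y^2.
\end{equation}

\begin{Claim}
There is a set $\cF$ of $J^{O(H)}$ functions on $\cV\times\cP$, bounded by $O(1)$,
such that the contribution of any cell is a sum of $Q$ expressions
$$\sum_{(q,q')\in\cV}\E_p\,\phi((q,q'),p)\,u_p(qx+q'y)+O(1),\qquad\phi\in\cF.$$
\end{Claim}

\begin{proof}
Put $g=\gcd(x,y)$. We may assume that $g\mid\Delta$, and fix integers $x_0,y_0$
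with $xy_0-yx_0=\Delta$. If $\psi(m)=ab$ and $\psi'(m)=cb'$, then
$a\ell'b-c\ell b'=\Delta$. Hence, for a unique $z\in\Z$,
\begin{equation}\label{param}
 \binom{\ell b'}{\ell'b}=\gamma\binom{x_0+zx/g}{y_0+zy/g}.
\end{equation}
This expresses $a$, $c$ and $m=(ab-\psi(0))/\ell$ as polynomials of degree at most
$3$ in $(q,q',r,r',z)$, with coefficients depending on the cell. Conversely,
\eqref{param} yields an $m$ with $a\mid\psi(m)$ and $c\mid\psi'(m)$ exactly when
$b$, $b'$ and $m$ are integers. That is a condition on $(q,q',r,r',z)$ modulo
$\ell\ell'$.

The first row of \eqref{param} gives
$$z=\frac{g\ell b'}a-g\,\zeta(q,q'),\qquad
 \zeta(q,q')=\frac{qx_0+q'y_0}{qx+q'y}.$$
For terms that occur in $S$ we have $a>A$ and $0<b'\leq N/C$, so
$g\ell b'/a\ll Q$. For two vectors that occur in the same cell,
$$g\,|\zeta(q,q')-\zeta(\tilde q,\tilde q')|
 =\frac{g\,|\Delta|\,|q\tilde q'-q'\tilde q|}{a\tilde a}
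 \ll\frac{TNY^2}{A^2}\ll J^2Q,$$
where we used $C\leq8JA$. Thus there is an integer $z_0$, depending only on the
cell, such that every relevant $z$ has the form $z_0+z_1+Qz_2$ with $0\leq z_1<Q$
and $|z_2|\leq J^3$. Moreover, for given $(q,q')$ and $z_1$, only $O(1)$ values of
$z_2$ are relevant.

Fix $z_1$. Then $1_\Omega(a,c,m,p)F(m)$, restricted by the integrality condition,
is a pattern in $w=(q,q',r,r',z_2)$ and $p$. Replace it by its approximant, sum
over $z_2$ and divide by $\log p$. This gives a function $\phi$ on $\cV\times\cP$
that is bounded by $O(1)$ and belongs to a set of $J^{O(H)}$ functions independent
of the cell. By \eqref{ubound} the error is $O(Y^2J^{-1}\log N)=O(1)$.
\end{proof}

Apply Lemma \ref{deviation} to this set $\cF$, with $\nu=O(H)$ chosen so that
$|\cF|M^{-\nu/4}\leq1/J$. This is permissible, since $Y\leq J^{1/3}$, $X\leq N$,
and $X\geq2J^{5\nu}$ if $C_0$ is large. A cell for which $(x,y)$ is not bad
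contributes $O(QY^{3/2})$. The number of the other cells is at most $O(1/J)$ times
the bound \eqref{cells}, and each contributes $O(QY^2\log N)$. Altogether
$$S\ll NT^{-1}\log N+T^{14}N\big(Y^{-1/2}+J^{-1}\log N\big)\ll NT^{-1}\log N.$$
This completes the proof of Proposition \ref{noncorr}, and hence of the Main
Theorem.\qed

\end{document}
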